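\documentclass[12pt,reqno]{amsart}
\usepackage{amsfonts,amsthm,amsmath,amssymb}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\oo}{\mathfrak o}
\newcommand{\OO}{\mathcal O}
\newcommand{\M}{\mathcal M}
\newcommand{\Tr}{\mathrm{Tr}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Menon-Hadamard difference sets]{Menon-Hadamard difference sets with arbitrary odd part}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Chen, and later Momihara and Xiang, constructed Menon-Hadamard difference sets in $H\times A^4$, where $|H|=4$ and $A$ is elementary abelian of odd order. We first extend the existence result to every abelian group $A$ of odd order. We then allow a larger $2$-part and prove that a finite group $K$ admits an abelian $2$-group $T$ such that $K\times T$ contains a Menon-Hadamard difference set if and only if the odd part of $|K|$ is a square. In fact, almost every $T$ for which $|K\times T|$ is a square will do. Consequently, abelian Menon-Hadamard difference sets of order $4^tm^2$ exist for every odd $m$ and all sufficiently large $t$, and Lander's conjecture is false for every odd prime.
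\end{abstract}

\maketitle

\section{Introduction}

A $(v,k,\lambda)$ {\it difference set} in a group $G$ of order $v$ is a set $D$ of $k$ elements such that every $g\neq 1$ in $G$ can be written as $xy^{-1}$ with $x,y\in D$ in exactly $\lambda$ ways. Its {\it order} is $k-\lambda$, and it is {\it reversible} if it is closed under inversion. When $(v,k,\lambda)=(4u^2,2u^2-u,u^2-u)$, we call $D$ a {\it Menon-Hadamard difference set} and $G$ a {\it Hadamard group}. We are concerned with which groups are Hadamard, and in particular with which values of $u$ occur.

Let us recall what is known for abelian groups. The Hadamard $2$-groups among them were determined by Turyn~\cite{T65}, Davis~\cite{Da} and Kraemer~\cite{Kr}. Examples with nontrivial Sylow $3$-subgroup were found in \cite{T84,ADJS}. For primes $p>3$, McFarland~\cite{M89} excluded the order $4p^2$. The order $4p^4$ was reached by Xia~\cite{X} for $p\equiv 3\pmod 4$, by van Eupen and Tonchev~\cite{ET} and Wilson and Xiang~\cite{WX} for some further primes, and by Chen~\cite{Ch} in general. Together with product and recursive constructions, these results give the following list.

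\begin{theorem}[{\cite[Theorem~VI.12.15]{BJL}}]\label{thm:known}
Let $T$ be an abelian group of order $2^{2d+2}$ and exponent at most $2^{d+2}$, and let $p_1,\ldots,p_t$ be odd primes, not necessarily distinct. Then every group
$T\times \Z_{3^{b_1}}^2\times\cdots\times\Z_{3^{b_s}}^2\times\Z_{p_1}^4\times\cdots\times\Z_{p_t}^4$
is Hadamard.
\end{theorem}

Momihara and Xiang~\cite{MX} gave two more general constructions in $H\times G$, where $|H|=4$ and $G$ is elementary abelian of order $q^4$, $q$ odd. Recently Schmidt~\cite{Sch} found, in groups $\Z_3^2\times T$, the first abelian examples having a character value not divisible by $u$. These groups already appear in Theorem~\ref{thm:known}, which to our knowledge still describes all known abelian Hadamard groups (cf.~\cite{KLS}). In all of them $u=2^a3^bw^2$, and the Sylow $p$-subgroups with $p>3$ are elementary abelian. (A nonabelian example with $u=5$ is due to Smith~\cite{Sm}.)

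In the negative direction, Lander~\cite{La} conjectured that if an abelian group $G$ contains a nontrivial difference set of order $n$, and a prime $p$ divides both $|G|$ and $n$, then the Sylow $p$-subgroup of $G$ is not cyclic. This was proved when $n$ is a power of a prime greater than $3$ in \cite{LMS}, and for Menon-Hadamard difference sets with $n\le 529$ in \cite{FLSS}.

We prove two existence theorems. The first keeps the $2$-part of order $4$ and removes the restriction to elementary abelian groups in \cite{Ch,MX}.

\begin{theorem}\label{thm:A}
Let $H$ be a group of order $4$ and $A$ any abelian group of odd order. Then $H\times A^4$ contains a Menon-Hadamard difference set, which can be chosen reversible if $H=\Z_2^2$.
\end{theorem}

The second, our main result, shows that once the $2$-part is allowed to grow, the only condition on the rest of the group is the obvious one.

\begin{theorem}\label{thm:B}
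Let $K$ be a finite group, not necessarily abelian, of order $2^\kappa m^2$ with $m$ odd. Let $e\ge 2$ be such that no prime divisor of $m$ is congruent to $-1$ modulo $2^e$. There is an integer $r=r(K,e)$ such that $K\times T$ is Hadamard for every abelian $2$-group $T$ satisfying the following conditions:
\begin{itemize}
\item[(i)] $|K\times T|$ is a square;
\item[(ii)] $\exp(T)\le 2^{-r}\sqrt{|T|}$;
\item[(iii)] $T$ has a subgroup isomorphic to $\Z_{2^e}^r$.
\end{itemize}
\end{theorem}

Every large $e$ satisfies the hypothesis. Taking $K=\Z_{m^2}$ and $T=\Z_{2^e}^r\times\Z_2^b$ with $b$ large and $er+b$ even, we obtain the following.

\begin{corollary}\label{cor:main}
For every odd $m$ and every sufficiently large $t$, there is a Menon-Hadamard difference set with $u=2^tm$ in an abelian group whose Sylow subgroups of odd order are all cyclic. In particular, Lander's conjecture fails for every odd prime $p$.
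\end{corollary}

This is the analogue, for Hadamard matrices developed over an abelian group, of the asymptotic existence theorems of Seberry~\cite{Se} for Hadamard matrices and of de Launey and Smith~\cite{dLS} for cocyclic ones.

\begin{remark}
Condition (i) is necessary. Condition (ii) is necessary up to the constant, since Turyn's exponent bound~\cite{T65} forces $\exp(T)\le 2|K|\sqrt{|T|}$. The hypothesis on $e$ cannot be weakened in general: if $K\ne1$ is a cyclic $p$-group and $p\equiv-1\pmod{\exp(T)}$, then $p$ is self-conjugate modulo $\exp(K\times T)$, and $K\times T$ is not Hadamard \cite{T65,La}. By the Hardy--Ramanujan formula, the proportion of abelian groups of order $2^n$ satisfying (ii) and (iii) tends to $1$. On the other hand, the value of $r$ produced by our proof is enormous. We do not estimate it, and we do not determine the smallest counterexample to Lander's conjecture.
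\end{remark}

Theorem~\ref{thm:A} is proved in Section~\ref{sec:padic} by lifting the first construction of \cite{MX} to a biquadratic extension of $\Q_p$. Section~\ref{sec:main}, which is independent of Section~\ref{sec:padic}, produces one $2$-group $T_0$ for which $K\times T_0$ is Hadamard. In the appendix we pass from $T_0$ to all the groups in Theorem~\ref{thm:B}.

\section{Preliminaries}

\subsection{Group rings and character sums}
A subset of a group $G$ is identified with the sum of its elements in the group ring. For $F=\sum_gF(g)g$, put $F^*=\sum_gF(g)g^{-1}$. We call $F$ {\it binary} if $F(g)=\pm1$ for all $g\in G$. The substitution $F=\pm(G-2D)$ gives the usual criterion: a group $G$ of even order is Hadamard if and only if
\begin{equation}\label{eq:crit}
FF^*=|G|\quad\text{for some binary }F\in\Z[G].
\end{equation}
It suffices that $FF^*$ be a scalar, as its coefficient at $1$ is $|G|$. For abelian $G$, the equation says that $|\psi(F)|^2=|G|$ for all characters $\psi$.

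We need the following classical fact on Eisenstein sums (see \cite{BEW}).

\begin{lemma}\label{lem:eis}
Let $p$ be an odd prime with $p\not\equiv-1\pmod{2^e}$, and let $\zeta$ be a primitive $2^e$th root of unity. Then $X\overline X=p$ for some $X\in\Z[\zeta]$.
\end{lemma}
\begin{proof}
Note that $e\ge2$. If $p\equiv1\pmod4$, write $p$ as a sum of two squares. Otherwise let $2^s$ exactly divide $p+1$, so that $s+1\le e$, and let $\chi$ be a multiplicative character of $\F_{p^2}$ of order $2^{s+1}$. Its restriction $\chi_0$ to $\F_p^*$ is nontrivial. Put $X=\sum_{\Tr(x)=1}\chi(x)$. Grouping the terms of the Gauss sum by trace gives $G_{p^2}(\chi)=X\,G_p(\chi_0)$, whence $|X|^2=p$.
\end{proof}

\subsection{Known constructions}
Let $G$ be abelian of order $M^2$. Four binary elements $f_1,\ldots,f_4\in\Z[G]$ form a {\it quadruple} on $G$ if each has coefficient sum $M$ and, for every nontrivial character $\psi$, one of the $\psi(f_i)$ is $\pm2M$ and the other three are $0$. The next lemma is due to Turyn~\cite{T84}.

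\begin{lemma}\label{lem:turyn}
\begin{itemize}
\item[(1)] If $G$ has a quadruple and $|H|=4$, then $H\times G$ contains a Menon-Hadamard difference set, which is reversible if $H=\Z_2^2$.
\item[(2)] If $G$ and $G'$ have quadruples, then so does $G\times G'$.
\end{itemize}
\end{lemma}
\begin{proof}
(1) Let $H=\{h_1,\ldots,h_4\}$ and $F=-h_1f_1+h_2f_2+h_3f_3+h_4f_4$. All character values of $H-2h_1$ have modulus $2$, so those of $F$ have modulus $2M$. If $H=\Z_2^2$, they are real, so $F^*=F$.

(2) From quadruples $(f_i)$ and $(g_i)$ form the binary elements
\begin{align*}
&\tfrac12\big((f_1+f_2)g_1+(f_1-f_2)g_2\big),&&\tfrac12\big((f_1+f_2)g_3+(f_2-f_1)g_4\big),\\
&\tfrac12\big((f_3+f_4)g_2+(f_3-f_4)g_1\big),&&\tfrac12\big((f_3+f_4)g_4+(f_4-f_3)g_3\big).
\end{align*}
The conditions are immediate for characters trivial on $G$ or on $G'$. For the remaining characters, note that each product $f_ig_j$ occurs exactly once.
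\end{proof}

Let $z$ be a central involution of a finite group $G$. A {\it $z$-array} on $G$ is a binary $F\in\Z[G]$ with $zF=-F$ and $FF^*=|G|(1-z)$; this is the $\pm1$ form of a semiregular difference set relative to $\langle z\rangle$. By \eqref{eq:crit}, a group $G_0$ of even order is Hadamard if and only if $G_0\times\langle z\rangle$ has a $z$-array. Moreover, if $G_0$ is Hadamard and $C$ has a $z$-array, then multiplying the two elements gives a $z$-array on $G_0\times C$. The following facts belong to the recursive theory of Jedwab~\cite{Je} and Davis and Jedwab~\cite{DJ}. They are used only in the appendix.

\begin{lemma}\label{lem:rec}
\begin{itemize}
\item[(1)] Let $z\ne z'$ be central involutions of $G$ lying in a subgroup $G_1$ of index $2$. If $G_1/\langle z'\rangle$ and $G_1/\langle zz'\rangle$ have $z$-arrays, then so does $G$.
\item[(2)] An abelian group $C$ of order $2^{2c+1}$ and exponent at most $2^{c+1}$ has a $z$-array for every involution $z$.
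\end{itemize}
\end{lemma}
\begin{proof}
(1) Pull the two arrays back to $F_1,F_2\in\Z[G_1]$. Then $z'F_1=F_1$ and $z'F_2=-F_2$, so $F_1F_2^*=0$. Also $F_1F_1^*=|G_1|(1-z)(1+z')$ and $F_2F_2^*=|G_1|(1-z)(1-z')$. Hence $F_1+xF_2$ is a $z$-array for any $x\in G\setminus G_1$.

(2) For $c=0$ take $1-z$. For $c\ge1$ the group $C$ is not cyclic, and it has a subgroup of index $2$ and exponent at most $2^c$ containing $z$ and a second involution. This is clear if $C$ is elementary abelian; otherwise halve a largest cyclic factor. Apply (1) and induction.
\end{proof}

\section{A $p$-adic generalization of Chen's construction}\label{sec:padic}

Throughout this section $p$ is an odd prime, $n\ge1$, and $\oo$ is the ring of $p$-adic integers. Let $\omega$ be a primitive $(p^2-1)$th root of unity in the unramified quadratic extension of $\Q_p$. Put $\theta=\omega^{(p+1)/2}$, so that $\theta^2$ is a nonsquare unit of $\oo$, and let $\pi^2=p$. The field $L=\Q_p(\theta,\pi)$ has the quadratic subfields
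\[
L_1=\Q_p(\theta),\qquad L_2=\Q_p(\pi),\qquad L_3=\Q_p(\theta\pi).
\]
Its ring of integers $\OO$ has the $\oo$-basis $1,\theta,\pi,\theta\pi$. Put $G=\OO/p^n\OO\cong\Z_{p^n}^4$ and $M=p^{2n}$.

\begin{theorem}\label{thm:quad}
The group $G$ has a quadruple.
\end{theorem}

The quadruple will be made from signed sums of the {\it lines} $vL_k$, where $v\in L^*$ and $k=1,2,3$. Subgroups of this kind over local rings were used by Leung and Ma~\cite{LM} to construct partial difference sets. The point here is that three families of lines can be described in common coordinates.

\begin{lemma}\label{lem:coord}
Every $v\in L^*$ can be written as
\[
v=c\,\pi^j\omega^i(1+p\theta x)(1+\pi y)(1+\theta\pi z),\qquad c\in\Q_p^*,\quad x,y,z\in\oo,
\]
and the coordinates $(j\bmod 2,\ i\bmod (p+1),\ x,y,z)$ are unique. Those of $v^{-1}$ are $(j,-i,-x,-y,-z)$. For $s\ge1$, the coordinates of the elements of $v(1+\pi^s\OO)$ fill out the box $\{j\}\times\{i\}\times X\times Y\times Z$, where
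\[
X=x+p^{\lceil s/2\rceil-1}\oo,\qquad Y=y+p^{\lfloor s/2\rfloor}\oo,\qquad Z=z+p^{\lfloor s/2\rfloor}\oo.
\]
\end{lemma}
\begin{proof}
Define $\Phi:\pi\OO\to1+\pi\OO$ by
\[
\Phi(pw+p\theta x+\pi y+\theta\pi z)=(1+pw)(1+p\theta x)(1+\pi y)(1+\theta\pi z).
\]
The valuation of $pw+p\theta x+\pi y+\theta\pi z$ is the least of the valuations of its four terms. Hence $\xi'-\xi\in\pi^s\OO$ implies $\Phi(\xi')/\Phi(\xi)\equiv1+\xi'-\xi\pmod{\pi^{s+1}}$. Thus $\Phi$ is an isometry. By counting it is bijective modulo each $\pi^s$, so it is bijective and maps cosets of $\pi^s\OO$ onto cosets of $1+\pi^s\OO$. Since $L^*=\langle\pi\rangle\times\langle\omega\rangle\times(1+\pi\OO)$, the first and last assertions follow. The second holds because $(1+\xi)(1-\xi)\in\Q_p^*$ for $\xi=p\theta x,\pi y,\theta\pi z$.
\end{proof}

The groups $L_1^*$, $L_2^*$, $L_3^*$ consist of the elements $c\omega^i(1+p\theta x)$, $c\pi^j(1+\pi y)$ and $c(\theta\pi)^j(1+\theta\pi z)$, respectively. So the lines of each family are labelled bijectively by
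\[
vL_1=\ell_1(j,y,z),\qquad vL_2=\ell_2(i,x,z),\qquad vL_3=\ell_3(i+j\tfrac{p+1}2,x,y).
\]
For a line $\ell$, the image $\bar\ell$ of $\ell\cap\OO$ in $G$ is a subgroup of order $M$. It depends on $x,y,z$ only modulo $p^n$, because $1+p^n\OO$ acts trivially on $G$. A nonzero element of $G$ is a set $v(1+\pi^s\OO)$ with $1\le s\le2n$, and so has a box. It lies in $\bar\ell$ if and only if some point of its box gives the label of $\ell$.

We now choose the signs. Let $d:\Z_{p+1}\to\{\pm1\}$ satisfy $d(i+\frac{p+1}2)=-d(i)$. Choose $\pm1$-valued functions $h_0$ on $\{0,\ldots,p-1\}$ and $\sigma_0$ on $\{0,\ldots,p-1\}^2$ with
\begin{equation}\label{eq:sums}
\sum_ah_0(a)=\sum_{a,b}\sigma_0(a,b)=\sum_{a,b}\sigma_0(a,b)h_0(a)h_0(b)=1.
\end{equation}
This is possible: $h_0(a)h_0(b)$ equals $1$ on an odd number $(p^2+1)/2$ of pairs, on which we give $\sigma_0$ the sum $1$, and equals $-1$ on an even number of pairs, on which we give $\sigma_0$ the sum $0$. For $Y=\sum_{k<t}a_kp^k+p^t\oo$ and $Z=\sum_{k<t}b_kp^k+p^t\oo$, with $t\ge 0$ and digits $a_k,b_k$, put
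\[
h(Y)=\prod_{k<t}h_0(a_k),\quad \sigma(Y,Z)=\prod_{k<t}\sigma_0(a_k,b_k),\quad \sigma'(Y,Z)=\sigma(Y,Z)h(Y)h(Z).
\]
By \eqref{eq:sums}, these three functions are additive when their arguments are subdivided into cosets of $p^{t+1}\oo$. Define elements of $\Z[G]$ by
\begin{align*}
P_0&=\sum_{j,Y,Z}\sigma(Y,Z)\,\bar\ell_1(j,Y,Z),&
P_1&=\sum_{j,Y,Z}(-1)^j\sigma'(Y,Z)\,\bar\ell_1(j,Y,Z),\\
P_2&=\sum_{i,X,Z}d(i)h(X)h(Z)\,\bar\ell_2(i,X,Z),&
P_3&=\sum_{i,X,Y}d(i)h(X)h(Y)\,\bar\ell_3(i,X,Y),
\end{align*}
where $j\in\Z_2$, $i\in\Z_{p+1}$ and $X,Y,Z\in\oo/p^n\oo$.

\begin{lemma}\label{lem:coef}
The coefficients of $P_0,P_1,P_2,P_3$ at $0$ are $2,0,0,0$. At any other element of $G$ they are four signs with product $1$.
\end{lemma}
\begin{proof}
The coefficient at $0$ is the sum of all the weights. By additivity, the coefficients at an element with box $\{j\}\times\{i\}\times X\times Y\times Z$ are
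\[
\sigma(Y,Z),\quad(-1)^j\sigma'(Y,Z),\quad d(i)h(X)h(Z),\quad(-1)^jd(i)h(X)h(Y).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:char}
For the trivial character $\psi$ of $G$, the numbers $\psi(P_k)/M$ are $2,0,0,0$. For any other character they are four signs with product $-1$.
\end{lemma}
\begin{proof}
The first assertion is clear. Let $\langle v,w\rangle$ be the coefficient of $\pi$ in $vw$ with respect to the basis $1,\theta,\pi,\theta\pi$. This form is unimodular on $\OO$. So the characters of $G$ are $\psi_w(v)=\zeta_{p^n}^{\langle v,w\rangle}$, $w\in G$, where $\zeta_{p^n}$ is a complex primitive $p^n$th root of unity. Moreover, $\psi_w(\bar\ell)$ is $M$ if $w\in\overline{\ell^\perp}$ and $0$ otherwise. We have $L_1^\perp=L_1$, $L_2^\perp=\theta L_2$, $L_3^\perp=L_3$ and $(vL_k)^\perp=v^{-1}L_k^\perp$. Therefore
\begin{gather*}
\ell_1(j,y,z)^\perp=\ell_1(j,-y,-z),\qquad
\ell_2(i,x,z)^\perp=\ell_2(\tfrac{p+1}2-i,-x,-z),\\
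\ell_3(i,x,y)^\perp=\ell_3(-i,-x,-y).
\end{gather*}
If $w\ne0$ has the box $\{j\}\times\{i\}\times X\times Y\times Z$, then the numbers $\psi_w(P_k)/M$ are
\begin{gather*}
\sigma(-Y,-Z),\qquad(-1)^j\sigma'(-Y,-Z),\\
-d(-i)h(-X)h(-Z),\qquad(-1)^jd(-i)h(-X)h(-Y),
\end{gather*}
and their product is $-1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:quad}]
For the four triples $\epsilon\in\{\pm1\}^3$ with $\epsilon_1\epsilon_2\epsilon_3=-1$, put
\[
f_\epsilon=\tfrac12(P_0+\epsilon_1P_1+\epsilon_2P_2+\epsilon_3P_3).
\]
Four signs with product $-1$ have sum $\pm2$, so $f_\epsilon$ is binary by Lemma~\ref{lem:coef}. By Lemma~\ref{lem:char}, its coefficient sum is $M$, and for nontrivial $\psi$ the number $2\psi(f_\epsilon)/M$ is a sum of four signs with product $1$. Such a sum is $0$ unless all four signs agree, and they agree for exactly one $\epsilon$.
\end{proof}

Theorem~\ref{thm:A} follows by writing $A$ as a product of cyclic groups of prime power order and applying Lemma~\ref{lem:turyn}.

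\begin{remark}
For $n=1$ we have $G=\F_{p^2}\oplus\pi\F_{p^2}$. The four sets on which $(P_2\pm P_3)/2$ equals $1$ or $-1$ are then sets of type Q of the kind constructed in \cite[Section~3]{MX}, with cyclotomic classes of index $p+1$. The use of the function $d$ in place of Chen's quadratic character comes from that paper.
\end{remark}

\section{Difference sets with a prescribed direct factor}\label{sec:main}

\subsection{The Setting}
Let $K,\kappa,m,e$ be as in Theorem~\ref{thm:B}. Call a group {\it admissible} if it is isomorphic to $\Z_{2^e}^a\times\Z_2^b$ for some $a,b\ge0$. This section is devoted to the following result.

\begin{theorem}\label{thm:one}
There is an admissible group $T_0$ such that $K\times T_0$ is Hadamard.
\end{theorem}

Put $R=\Z[\frac12]$ and $\Lambda=R[K]$. For admissible $T$, an element $F=\sum_{t\in T}f_tt$ of $\Lambda[T]=R[K\times T]$ is {\it perfect of level} $c\in\Z$ if
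\[
FF^*=4^cm^2.
\]
The $f_t\in\Lambda$ are the {\it slices} of $F$, and $\{t\mid f_t\ne0\}$ is its {\it support}. By \eqref{eq:crit}, we are looking for a perfect element all of whose slices are binary.

We keep track only of how often each slice occurs, up to sign. Let $\M$ be the additive monoid of finite formal sums $\sum\lambda_a[a]$, where $a\in\Lambda$ and $0\le\lambda_a\in R$, with the conventions $[-a]=[a]$ and $[0]=0$. The {\it profile} of a perfect element $F$ of level $c$ is
\[
4^{-c}\sum_{t\in T}[f_t]\in\M.
\]
An element of $\M$ is {\it realizable} if it is the profile of a perfect element over some admissible group. It is {\it full} if the $a$ occurring in it with positive coefficient span $\Lambda$ over $R$. Regarding the elements of $\Lambda$ as column vectors indexed by $K$, define the {\it Gram matrix}
\[
\Gamma\Big(\sum\lambda_a[a]\Big)=\sum\lambda_a\,aa^{\mathsf T}.
\]
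If $\mu$ is realizable, then $\Gamma(\mu)$ has trace $m^2$, as one sees from the coefficient of $1$ in $FF^*$.

We will show that the realizability of a full element depends only on its Gram matrix. We then find a full realizable element with the same Gram matrix as a combination of binary slices.

\subsection{Operations on profiles}
The basic device goes back to McFarland~\cite{M73} and Dillon~\cite{Di}; see also \cite{Ag,ACD}. Let $W$ be admissible and let $E$ be an elementary abelian $2$-group of order $n$. Suppose that for each character $\chi$ of $E$ we have a perfect element $F_\chi=\sum_wf_{\chi,w}w\in\Lambda[W]$ of level $c$. The elements $u_\chi=\sum_{x\in E}\chi(x)x$ are $n$ times the primitive idempotents of $\Q[E]$. Hence
\begin{equation}\label{eq:rows}
\sum_\chi F_\chi u_\chi=\sum_{w\in W}\sum_{x\in E}\Big(\sum_\chi\chi(x)f_{\chi,w}\Big)wx
\end{equation}
is perfect over $W\times E$, of level $c+\log_2n$.

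\begin{lemma}\label{lem:mix}
A realizable element is realized at all sufficiently large levels. A convex combination of realizable elements with coefficients in $R$ is realizable.
\end{lemma}
\begin{proof}
Let $F$ and $F'$ be perfect of level $c$ over $T$ and $T'$, with profiles $\mu$ and $\mu'$. Apply \eqref{eq:rows} with $n=2$ to $F$ and $zF'$, where $W=T\times T'\times\langle z\rangle$ and $z$ has order $2$. The two supports are disjoint, so the result has level $c+1$ and profile $(\mu+\mu')/2$. The case $\mu=\mu'$ gives the first assertion. The second follows by repeated averaging.
\end{proof}

The next lemma lets us make copies of $F$ overlap in a prescribed pattern. In cryptographic terms it provides a perfect randomized encoding~\cite{AIK} of an arbitrary function, and its proof uses masking in the spirit of Beaver~\cite{Be}. Groups are written additively in this lemma, and an {\it affine map} is a homomorphism followed by a translation.

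\begin{lemma}\label{lem:enc}
Let $T$ be a finite abelian $2$-group and $A$ a finite elementary abelian $2$-group. There are an integer $N$ and a partition of $W=T^N\times A$ into sets $W_\alpha$, $\alpha\in A$, with the following property. For every function $g:T\to A$ there are injective affine maps $\phi_r:T\to W$, $r\in T^N$, such that for each $t\in T$ the map $r\mapsto\phi_r(t)$ is a bijection from $T^N$ onto $W_{g(t)}$.
\end{lemma}
\begin{proof}
Let $\mathcal F$ be the set of all functions $T\to A$, and put $(\Delta_sh)(t)=h(t)-h(t+s)$ for $h\in\mathcal F$. The augmentation ideal of $\F_2[T]$ is nilpotent, so there is $d\ge1$ such that every product of $d$ operators $\Delta_s$ annihilates $\mathcal F$. Let $N=d|\mathcal F|$, and index the coordinates of $T^N$ by the pairs $(j,h)$ with $1\le j\le d$ and $h\in\mathcal F$. Define
\[
Q(y)=\sum_{j,h}h(y_{j,h}),\qquad W_\alpha=\{(y,a)\in T^N\times A\mid Q(y)+a=\alpha\}.
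\]
Given $g$ and $r=(r_{j,h})$, set $g_1=g$ and $g_{j+1}=\Delta_{r_{j,g_j}}g_j$, so that $g_{d+1}=0$. Put $\phi_r(t)=(y(t),-\gamma)$, where
\[
y(t)_{j,h}=\begin{cases}r_{j,h}+t,&\text{if }h=g_j,\\ r_{j,h},&\text{otherwise,}\end{cases}
\qquad\quad \gamma=\sum_{j=1}^d\sum_{h\ne g_j}h(r_{j,h}).
\]
Neither the functions $g_j$ nor $\gamma$ depend on $t$, so $\phi_r$ is affine and injective. Furthermore,
\[
Q(y(t))-\gamma=\sum_{j=1}^dg_j(t+r_{j,g_j})=\sum_{j=1}^d\big(g_j(t)-g_{j+1}(t)\big)=g(t),
\]
that is, $\phi_r(t)\in W_{g(t)}$. Now fix $t$. From $y(t)$ and $g_1$ we recover all $r_{1,h}$, hence $g_2$, hence all $r_{2,h}$, and so on. Thus $r\mapsto\phi_r(t)$ is injective. It is bijective because $|W_{g(t)}|=|T|^N$.
\end{proof}

\begin{lemma}\label{lem:merge}
Let $F=\sum f_tt$ be perfect, with support $S$ and profile $\mu$.
\begin{itemize}
\item[(1)] Choose any collection of disjoint pairs $\{t,t'\}\subseteq S$. In the sum defining $\mu$, replace $[f_t]+[f_{t'}]$ by $\frac12[f_t+f_{t'}]+\frac12[f_t-f_{t'}]$ for every chosen pair. The result is realizable.
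\item[(2)] If $|S|$ is a power of $2$, then there is a perfect element each of whose slices is $\pm f_t$ for some $t\in S$.
\end{itemize}
\end{lemma}
\begin{proof}
In case (1), choose an elementary abelian $2$-group $A$ and a function $g:T\to A$ whose nonempty fibres on $S$ are the chosen pairs and the remaining singletons. In case (2), take $|A|=|S|$ and let $g$ map $S$ bijectively onto $A$. Apply Lemma~\ref{lem:enc}. Each $F_r=\sum_tf_t\phi_r(t)\in\Lambda[W]$ is a translate of an embedded copy of $F$, and so is perfect of the same level as $F$. Index the characters of an elementary abelian group $E$ of order $n=|T|^N$ by $r\in T^N$, and form \eqref{eq:rows}.

Let $w\in W_\alpha$ and $t\in S$. There is exactly one $r$ with $\phi_r(t)=w$ if $g(t)=\alpha$, and there is none otherwise. Different $t$ give different $r$, since each $\phi_r$ is injective. The $n^2$ slices at the points $(w,x)\in W_\alpha\times E$ are therefore as follows. If $S\cap g^{-1}(\alpha)$ is empty, they vanish. If it is $\{t\}$, they are all $\pm f_t$. If it is $\{t,t'\}$, they have the form $\chi(x)f_t+\chi'(x)f_{t'}$ with characters $\chi\ne\chi'$ depending on $w$; so half of them are $\pm(f_t+f_{t'})$ and half are $\pm(f_t-f_{t'})$. In the profile, the factor $n^2$ is cancelled by the increase in level. Both assertions follow.
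\end{proof}

A {\it move} is a replacement
\[
\rho+\lambda\big([a]+[b]\big)\ \longrightarrow\ \rho+\tfrac\lambda2\big([a+b]+[a-b]\big),
\]
where $\rho\in\M$, $a,b\in\Lambda$ and $0\le\lambda\in R$. (Moves play the role of the two-level Hadamard operations in the exact synthesis of quantum circuits~\cite{GS}.) Let $\sim$ be the equivalence relation on $\M$ generated by the moves. It is compatible with addition and with multiplication by positive elements of $R$. The case $a=b$ gives the move $\lambda[a]\to\frac\lambda4[2a]$.

\begin{lemma}\label{lem:inv}
If $\mu$ is realizable and $\mu\sim\nu$, then $\nu$ is realizable.
\end{lemma}
\begin{proof}
Suppose that the left side of a move is realizable. If $a=0$ or $b=0$, the two sides are equal. Otherwise realize the left side at a level $c$ for which $4^c\lambda$ is an integer. The support then contains $4^c\lambda$ disjoint pairs with slices $\pm a$ and $\pm b$, and Lemma~\ref{lem:merge}(1) realizes the right side.

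Conversely, suppose that the right side is realizable, and write $\rho=\sum\lambda_x[x]$. Apply a move to the pair $a+b,a-b$, and the move $\lambda_x[x]\to\frac14\lambda_x[2x]$ to each term of $\rho$. By the first paragraph,
\[
\tfrac14\Big(\sum\lambda_x[2x]+\lambda[2a]+\lambda[2b]\Big)
\]
is the profile of a perfect element $F$. The profile of $F/2$ is the left side.
\end{proof}

\begin{lemma}\label{lem:gram}
If $\mu,\nu\in\M$ are full and $\Gamma(\mu)=\Gamma(\nu)$, then $\mu\sim\nu$.
\end{lemma}
\begin{proof}
We first find $\rho\in\M$ with
\begin{equation}\label{eq:stable}
\mu+\rho\sim\nu+\rho.
\end{equation}
Let $V$ be the free $R$-module on the symbols $[a]=[-a]$, $a\neq 0$, modulo the relations $[a+b]+[a-b]=2[a]+2[b]$. Define $\beta:\Lambda\times\Lambda\to V$ by $\beta(a,b)=\frac14([a+b]-[a-b])$. Then $\beta$ is symmetric, $\beta(0,b)=0$ and $\beta(a,a)=[a]$. The relations give
\[
\beta(a+a',b)+\beta(a-a',b)=2\beta(a,b).
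\]
Taking $a'=a$ shows that the right side is $\beta(2a,b)$. Since $2$ is invertible, $\beta$ is additive in each variable, and hence $R$-bilinear. Thus $[a]=\sum_{g,h\in K}a(g)a(h)\beta(g,h)$ in $V$, and the image of $\mu$ in $V$ depends only on $\Gamma(\mu)$. So $\mu-\nu$ is an $R$-combination of the relations. This means that $\mu-\nu=\sum_i(\sigma_i-\tau_i)$ with $\sigma_i,\tau_i\in\M$ and $\sigma_i\sim\tau_i$. Then $\mu+\sum\tau_i=\nu+\sum\sigma_i\sim\nu+\sum\tau_i$, which is \eqref{eq:stable}.

It remains to cancel $\rho$. Say that $\mu$ {\it supplies} $\tau\in\M$ if $\mu\sim\mu'+\varepsilon\tau$ for some $\mu'\in\M$ and some $\varepsilon=2^{-n}$, $n\ge0$. Any smaller power of $2$ then works as well. If $\mu$ supplies $\tau$ and $\tau'$, then it supplies $\tau+\tau'$, as we see by splitting $\mu$ into two halves. The moves now show that the set of $a$ such that $\mu$ supplies $[a]$ is closed under sums, differences and halving. It contains every $a$ occurring in $\mu$, so it is all of $\Lambda$ because $\mu$ is full. Hence $\mu$ supplies $\rho$, say $\mu\sim\mu'+\varepsilon\rho$. By \eqref{eq:stable},
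\[
\mu+\varepsilon\mu\sim\mu'+\varepsilon(\rho+\mu)\sim\mu'+\varepsilon(\rho+\nu)\sim\mu+\varepsilon\nu.
\]
Using this $1/\varepsilon$ times gives $2\mu\sim\mu+\nu$. By symmetry $2\nu\sim\mu+\nu$, and therefore $\mu\sim\nu$.
\end{proof}

\subsection{The Construction}
The elements $mg$, $g\in K$, are perfect over the trivial group. The average of the Gram matrices of their profiles is $2^{-\kappa}I$, which is also the Gram matrix of a uniform combination of all binary elements. However, the $mg$ span only $m\Lambda$, and the weights $1/|K|$ are not in $R$ when $m>1$. The next two lemmas remove these two obstacles.

\begin{lemma}\label{lem:prim}
Let $C=\langle x\rangle$ be cyclic of order $2^e$. For each prime $p\mid m$ there is $U_p\in R[C]$ with $U_pU_p^*=m^2$ and $U_p\notin pR[C]$.
\end{lemma}
\begin{proof}
Let $p^\alpha$ exactly divide $m$, take $X$ from Lemma~\ref{lem:eis}, and choose a polynomial $Y$ over $\Z$ with $Y(\zeta)=mp^{-\alpha}X^{2\alpha}$. Then $|Y(\zeta)|=m$. We have $X\notin p\Z[\zeta]$, and $\Z[\zeta]/(p)$ has no nonzero nilpotent elements. Hence $Y(\zeta)\notin p\Z[\zeta]$. With $z=x^{2^{e-1}}$, put
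\[
U_p=m\,\frac{1+z}2+Y(x)\,\frac{1-z}2.
\]
Since $Y(x)Y(x^{-1})\equiv m^2\pmod{1+z}$, we get $U_pU_p^*=m^2$. The substitution $x\mapsto\zeta$ sends $U_p$ to $Y(\zeta)$, so $U_p\notin pR[C]$.
\end{proof}

For $f\in\Lambda$, write $f^{[2]}=\sum_gf(g)^2g$. This is the diagonal of $\Gamma([f])$.

\begin{lemma}\label{lem:diag}
Let $J$ be the $R$-span of $\{f^{[2]}\mid f\in\Lambda,\ ff^*=m^2\}$. Then $J$ contains the sum $K$ of all group elements.
\end{lemma}
\begin{proof}
Since $f$ may be replaced by $gf$, the module $J$ is a left ideal. It contains $m^2$, so we may assume $m>1$. Let $p\mid m$ be prime and write $m=nm_p$, where $n$ is a power of $p$ and $p\nmid m_p$. Let $S$ be a Sylow $p$-subgroup of $K$, so that $|S|=n^2$, and let $N$ be a normal subgroup of $S$ of order $n$. Then $\eta=N/n$ is a central idempotent of $\Q[S]$ with $\eta^*=\eta$. Hence, for $x\in S$, both elements
\[
f=m(1-\eta\pm x\eta)=m_p(n-N\pm xN)\in\Lambda
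\]
satisfy $ff^*=m^2$. Taking the minus sign with $x=1$, and the plus sign with $x\notin N$, we find that $J$ contains
\[
m_p^2(n^2-4n+4N)\quad\text{and}\quad m_p^2(n^2-2n+N+xN)\quad(x\in S\setminus N).
\]
Since $m_p^2n^2\in J$, it follows that $m_p^2(xN-n)\in J$ for all $x\in S$. Summing over the $n$ cosets of $N$ gives $m_p^2S\in J$, and hence $m_p^2K\in J$. Finally, the integers $m_p^2$, $p\mid m$, have greatest common divisor $1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:one}]
By Lemma~\ref{lem:diag}, there are finitely many $f_j\in\Lambda$ with $f_jf_j^*=m^2$ such that $2^{-\kappa}K$ is an $R$-combination of the $f_j^{[2]}$. Consider the perfect elements $m$, $f_j$ and $U_p$ ($p\mid m$). For each such element $F$, take the family of profiles of the $gF$, indexed by $g\in K$. List all these profiles, with repetitions, as $\mu_1,\ldots,\mu_n$. Let $\mathcal A$ be the set of $\lambda\in\mathbb R^n$ such that
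\[
\sum_i\lambda_i\Gamma(\mu_i)=2^{-\kappa}(I+B)
\]
for a matrix $B=B(\lambda)$ with zero diagonal. Comparing traces gives $\sum\lambda_i=1$ on $\mathcal A$. The set $\mathcal A$ is an affine space defined over $\Q$, and it meets $R^n$ by the choice of the $f_j$. Its direction space has a basis of integer vectors, so $\mathcal A\cap R^n$ is dense in $\mathcal A$.

The average of the Gram matrices in any one family has constant diagonal $m^2/|K|=2^{-\kappa}$. For the family of $F=m$ the average is $2^{-\kappa}I$. Give this family a total weight close to $1$ and the other families small positive weights, distributed uniformly within each family. We obtain a point of $\mathcal A$ at which
\begin{equation}\label{eq:open}
\lambda_i>0\ \text{ for all }i,\qquad\sum_{\{g,h\}}|B_{g,h}|<1,
\end{equation}
the sum being over the $2$-subsets of $K$. These conditions are open, so they hold at some $\lambda\in\mathcal A\cap R^n$. Fix such a $\lambda$ and put $\mu=\sum\lambda_i\mu_i$.

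By Lemma~\ref{lem:mix}, $\mu$ is realizable. It involves $[ag]$ whenever $g\in K$ and $a$ is $m$ or a nonzero coefficient of some $U_p$. These numbers $a$ generate the unit ideal of $R$ by Lemma~\ref{lem:prim}, so $\mu$ is full. Next put
\[
\nu=2^{-\kappa-|K|}\sum_s\Big(1+\sum_{\{g,h\}}B_{g,h}\,s(g)s(h)\Big)[s],
\]
where $s$ runs over all $2^{|K|}$ binary elements of $\Lambda$. The coefficients lie in $R$, and they are positive by \eqref{eq:open}. The binary elements span $\Lambda$, so $\nu$ is full. By orthogonality of the monomials in the signs $s(g)$, the coefficients of $\nu$ add up to $2^{-\kappa}$, and
\[
\Gamma(\nu)=2^{-\kappa}(I+B)=\Gamma(\mu).
\]

Lemmas~\ref{lem:gram} and~\ref{lem:inv} now show that $\nu$ is the profile of a perfect element, of level $c$ say. Its nonzero slices are binary, and their number is $4^c2^{-\kappa}$, a power of $2$. By Lemma~\ref{lem:merge}(2), there is a perfect element over an admissible group $T_0$ all of whose slices are binary. We may take $c$ large, so that $T_0\ne1$. Then $K\times T_0$ is Hadamard by \eqref{eq:crit}.
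\end{proof}

Since $\Z_2^2$ is Hadamard and products of Hadamard groups are Hadamard, Theorem~\ref{thm:one} already implies Corollary~\ref{cor:main}.

\section*{Appendix}

Here we deduce Theorem~\ref{thm:B} from Theorem~\ref{thm:one}. Let $T_0=\Z_{2^e}^a\times\Z_2^b$ be such that $K\times T_0$ is Hadamard. Call an abelian $2$-group $T$ {\it large} if it has the following properties:
\begin{itemize}
\item[(L1)] $|K\times T|$ is a square;
\item[(L2)] $|T|\ge|T_0|\exp(T)^2$;
\item[(L3)] in a decomposition of $T$ into cyclic factors one can mark two disjoint families, one of $a+3$ factors of order at least $2^e$ and one of $b+3$ factors of order at least $2$.
\end{itemize}
If $r\ge a+b+6$ and $4^r\ge|T_0|$, then every $T$ in Theorem~\ref{thm:B} is large. So the theorem is the case $\widetilde T=T\times\langle z\rangle$ of the following statement.

\medskip
\noindent{\bf Claim.} {\it Let $z$ be an involution of an abelian $2$-group $\widetilde T$ such that $T=\widetilde T/\langle z\rangle$ is large. Then $K\times\widetilde T$ has a $z$-array.}

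\begin{proof}
We use induction on $|T|$. Call a marked factor {\it long} if its order exceeds the bound prescribed for its family in (L3).

Suppose first that each family has at most two long factors. Then $T$ has at least $a+1$ factors $\Z_{2^e}$ and at least $b+1$ factors $\Z_2$. An involution of a finite abelian $2$-group lies in a cyclic direct factor, so $\widetilde T=Z\times T'$ with $Z$ cyclic and $z\in Z$. Since $T\cong Z/\langle z\rangle\times T'$, the group $T_0$ is a direct factor of $T'$. Thus $\widetilde T=T_0\times C$ with $z\in C$. By (L1) we have $|C|=2|T|/|T_0|=2^{2c+1}$ for some $c$, and by (L2) we have $\exp(C)\le2\exp(T)\le2^{c+1}$. Lemma~\ref{lem:rec}(2) gives a $z$-array on $C$, and hence one on $(K\times T_0)\times C$.

Now suppose that some family has three long factors. If exactly one factor of $T$ has order $\exp(T)$, call it $X$; its order exceeds $2^e$ by (L3). Otherwise let $X$ be one of the three long factors. In either case, let $Y_1,Y_2$ be two of these three that differ from $X$. Let $T_1$ be the subgroup of index $2$ in $T$ obtained by halving $X$, and let $\widetilde T_1$ be its preimage in $\widetilde T$.

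The involutions of $Y_1$ and $Y_2$ generate a group $\Z_2^2$. Squaring a preimage defines a homomorphism from this group to $\langle z\rangle$. So one of its three involutions, say $v$, lifts to an involution $z'\in\widetilde T_1$. Up to isomorphism, $T_2=T_1/\langle v\rangle$ arises from $T_1$ by halving $Y_1$ or $Y_2$. It has order $|T|/4$ and satisfies (L1) and (L3).

We check (L2) for $T_2$. If $X$ was the only factor of maximal order, then $\exp(T_2)\le\exp(T)/2$, which suffices. Otherwise $T$ has two factors of maximal order. By (L3), the product of the remaining factors has order at least $2^{e(a+1)+b+3}\ge4|T_0|$, so $|T_2|\ge|T_0|\exp(T)^2$. Thus $T_2$ is large.

Both $\widetilde T_1/\langle z'\rangle$ and $\widetilde T_1/\langle zz'\rangle$ have quotient $T_2$ by the image of $z$. By induction, their products with $K$ have $z$-arrays, and Lemma~\ref{lem:rec}(1) gives a $z$-array on $K\times\widetilde T$.
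\end{proof}

\end{document}
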